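# Primes in short intervals and pair correlation over a fixed finite field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $\varepsilon>0$ and an odd prime power $q\ge q_0(\varepsilon)$. We prove the Goldston–Montgomery conjecture on the variance of primes in short intervals of $\mathbb F_q[t]$, for all lengths $H\le X^{1-\varepsilon}$ as $X\to\infty$. In the same range we prove Rodgers's conjecture for almost-primes and the Good–Churchhouse conjecture for the Möbius function. We also prove Montgomery's pair correlation conjecture for the corresponding $L$-functions, for any prescribed bounded Fourier support once $q$ is large. The main step is a coefficientwise form of the $2\times2$ ratios conjecture, with a power saving.

## 1. Introduction

Let $q$ be a power of an odd prime $p$, and let $\mathcal M_n$ be the set of monic polynomials of degree $n$ in $\mathbb F_q[t]$. Let $\Lambda_i=\mu*\deg^i$, so that $\Lambda_1$ is the von Mangoldt function. For $0\le h\le n-2$ put
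$$X=q^n,\qquad H=q^{h+1},\qquad m=n-h-1=\log_q(X/H).$$
For $f$ uniform in $\mathcal M_n$, let $\operatorname{Cov}_{i,j}$ be the covariance of the sums of $\Lambda_i$ and $\Lambda_j$ over the interval $\{g:\deg(g-f)\le h\}$. Let $\operatorname{Var}_\mu$ be the variance of the sum of $\mu$ over this interval.

The conjectures of Goldston–Montgomery [GM] (for $i=j=1$), Rodgers [Ro], and Good–Churchhouse [GC] translate to
$$\operatorname{Cov}_{i,j}\sim \frac{ij}{i+j-1}\,H\,m^{i+j-1},\qquad \operatorname{Var}_\mu\sim(1-1/q)H,$$
for $q$ fixed, $X\to\infty$ and $H\le X^{1-\varepsilon}$.

### Previous results

Keating–Rudnick [KR1, KR2] and Rodgers [Ro] evaluated these quantities in the limit $q\to\infty$ with $n$ fixed, using Katz's equidistribution theorem [K1]. That theorem saves only $q^{-1/2}$ and gives no asymptotic for fixed $q$.

For fixed $q$, Sawin–Shusterman [SS] proved the prime pair conjecture with a power saving when $q>685090p^2$. They list the Möbius variance as a problem for future work. Gou–Wang–Xu [GWX, Theorem 1.6] proved the prime pair asymptotic for all odd $q>10^{200}$, with error $O_q(X^{23/24})$ uniformly in the shift. Summing over shifts gives the variance of primes for $H\le X^{1/24}$, which is the best range I know. Even square-root errors for prime pairs, summed in this way, would reach only $H\approx X^{1/2}$.

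Sawin [Sa] derived the moment conjectures for the family of characters used below from a cohomological hypothesis. For the different family of quadratic characters, moments and ratios for large fixed $q$ follow from homological stability [BDPW, MPPR, Wa].

### New results

**Theorem 1.** *There is an absolute constant $C_0$ with the following property. Let $0<\varepsilon<1$, let $q\ge C_0^{1/\varepsilon}$ be odd, and let $H\le X^{1-\varepsilon}$. Then for $i,j\ge1$,*
$$\frac{\operatorname{Cov}_{i,j}}H=\Pi_{i,j}(m)+O_{q,i,j}\big(m^{i+j-2}H^{-1/4}+(H/X)^{1/100}\big),$$
$$\frac{\operatorname{Var}_\mu}H=1-\frac1q+O_q\big((H/X)^{1/100}\big).$$
*The polynomial $\Pi_{i,j}$, defined by (2.2), has leading term $\frac{ij}{i+j-1}m^{i+j-1}$. For primes, $\Pi_{1,1}(m)=m-\frac q{q-1}$.*

A *character of level $m$* is a character of $1+u\mathbb F_q[u]$ modulo $u^{m+1}$, evaluated at $u^{\deg f}f(1/u)$ for monic $f$. It is *primitive* if it is not of level $m-1$. Write $\mathbb E_m$ for the average over primitive characters of level $m$, and put $N=m-1$. By Weil's Riemann hypothesis,
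$$\mathcal L(x,\chi):=\sum_f\chi(f)(x/\sqrt q)^{\deg f}=\det(1-x\Theta_\chi),\qquad\Theta_\chi\in U(N).$$
Let $R_n(A,\chi)$ be the coefficient of $y^n$ in $\mathcal L(Ay,\chi)/\mathcal L(y,\chi)$. With $\varpi$ running over primes and $d=\deg\varpi$, put
$$\mathcal A(U,U';z)=\prod_\varpi\Big(1-\frac{(U^d-z^d)(U'^d-z^d)}{(q^d-U^d)(q^d-U'^d)}\Big),$$
which is holomorphic for $|U|,|U'|,|z|<\sqrt q$. The ratios recipe [CFZ] gives the main term
$$\mathcal R_m=\frac{(1-Az)(1-Bz)\mathcal A(Az,Bz;z)-z(ABz)^{N}(1-A)(1-B)\mathcal A(B^{-1},A^{-1};z)}{(1-z)(1-ABz)}.$$
Throughout, $C$ denotes an absolute constant that may change from line to line.

**Theorem 2.** *For odd $q\ge2^{20}$, all $n,m\ge1$, and $\frac12\le|A|,|B|\le2$,*
$$\big|\mathbb E_m\,R_n(A,\chi)R_n(B,\bar\chi)-[z^n]\mathcal R_m\big|\le C^{n+m}q^{1/2-m/78}.$$

**Corollary 3.** *Let $\beta\ge1$ and let $q\ge C_0^\beta$ be odd. For $1\le n\le\beta m$,*
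$$\mathbb E_m|\operatorname{Tr}\Theta_\chi^n|^2=\min(n,N)+O_q\big(q^{-n/4}+q^{-|n-N|/4}+q^{-m/100}\big).$$

By Poisson summation, the pair correlation of the zeros therefore tends to $1-(\sin\pi x/\pi x)^2$ against Schwartz functions with Fourier support in $[-\beta,\beta]$.

Prime fields are included in all three statements. The lower bound on $q$ depends on $\varepsilon$ or $\beta$; I do not remove this dependence, and I do not treat characteristic $2$.

### Method

We sort off-diagonal pairs $(f,g)$ by the order of $d\log(f/g)$ at an auxiliary prime of degree $k\asymp m$. Geometrically, this places a difference operator at each of $k$ points. The weak Lefschetz theorem moves the problem to a linear space at infinity in a family of characters. There the $k$ points are degenerate critical points of the phase, and stationary phase factors the cohomology as a tensor product.

A monodromy computation in the style of Katz, together with the hook decomposition used by Rodgers, gains one unit of weight at a positive proportion of the $k$ points. These gains add up.

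## 2. Reduction to one estimate

Write $\mathcal L=\sum\lambda_ax^a$ and $1/\mathcal L=\sum\eta_bx^b$. Put $\mu_b(f)=\sum_{d\mid f,\ \deg d=b}\mu(d)$. For $a+b=n$,
$$\lambda_a\eta_b=q^{-n/2}\sum_{f\in\mathcal M_n}\mu_b(f)\chi(f).$$

**Proposition 4.** *Let $q$ be odd, $a+b=a'+b'=n$, and $\min(a,a')\le m/2$. Then*
$$\Big|\mathbb E_m\,\lambda_a\eta_b\overline{\lambda_{a'}\eta_{b'}}-q^{-n}\sum_{f\in\mathcal M_n}\mu_b(f)\mu_{b'}(f)\Big|\le C^nq^{1/2-m/78}.$$

Sections 3–6 prove this. We first deduce the main results.

**Proof of Theorem 2.** Let $M$ and $\Xi$ be the series whose coefficients of $A^aB^{a'}z^n$ are, respectively, the average and the diagonal term in Proposition 4. By multiplicativity, as in [Ro],
$$\Xi=\prod_\varpi\Big(1+\frac{(A^d-1)(B^d-1)z^d}{q^d-(ABz)^d}\Big)=\frac{(1-Az)(1-Bz)}{(1-z)(1-ABz)}\mathcal A(Az,Bz;z).$$
Define an involution by
$$(\iota\Phi)(A,B;z)=(ABz)^N\Phi\big(1/(Bz),1/(Az);z\big).$$
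Then $\mathcal R_m=\Xi+\iota\Xi$. The functional equation $\lambda_a\overline{\lambda_{a'}}=\lambda_{N-a'}\overline{\lambda_{N-a}}$ gives $\iota M=M$.

The function $\Upsilon=(1-ABz)\Xi$ is $O(q^{1/2})$ for $|A|,|B|\le q^{1/4}$ and $|z|\le1/2$. Its coefficient of $A^aB^{a'}z^n$ is therefore $O(2^nq^{1/2-(a+a')/4})$. Let $\Upsilon_0$ consist of the terms with $a+a'\le N$, and let $\mathcal R^0$ be obtained from $\mathcal R_m$ by replacing $\Upsilon$ with $\Upsilon_0$.

On $|z|=1/8$ we have $|ABz|\le1/2$, and each of $A,B,1/(Az),1/(Bz)$ has modulus at most $16\le q^{1/4}/2$. Hence
$$[z^n](\mathcal R_m-\mathcal R^0)=O(C^{n+m}q^{1/2-m/4}).$$

A monomial $A^aB^{a'}z^n$ of $\Upsilon_0$ contributes
$$A^aB^{a'}z^n\sum_{v=0}^{N-a-a'}(ABz)^v$$
to $\mathcal R^0$. Thus $\mathcal R^0$ is $\iota$-invariant, is supported on $0\le a,a'\le N$, and agrees with $\Xi$ in all coefficients with $a+a'\le N$. Proposition 4 compares these coefficients with those of $M$. The involution carries each remaining coefficient to one of these, with smaller $n$. Summing over $a,a'$ proves the theorem. ∎

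**Proof of Theorem 1.** Choose $C_0\ge2^{20}$ so that $C^{n+m}\le q^{m/1000}$ whenever $n\le m/\varepsilon$. Put $A=e^s$ and $B=e^{s'}$. On $\mathcal M_n$ we have $\Lambda_i=\sum_aa^i\mu_{n-a}$, so Parseval's identity gives
$$\frac{\operatorname{Cov}_{i,j}}H=\partial_s^i\partial_{s'}^j\Big|_{0}\ \sum_{m'=1}^m(1-q^{-1})q^{m'-m}\,\mathbb E_{m'}R_n(A,\chi)R_n(B,\bar\chi).\tag{2.1}$$
Apply Theorem 2 and sum the geometric series. Up to $O_q(q^{-m/90})$, the sum is the Laurent coefficient of $z^n$, on $|z|=1/8$, of a function $\Phi$. This function is $\mathcal R_m$ with $(ABz)^N$ replaced by $(q-1)(ABz)^m/(qABz-1)$.

Take $|s|=1/(2m)$ and $|s'|=1/(4m)$, and move the contour to $|z|=q^{1/4}$. The numerator of $\Phi$ vanishes at $ABz=1$, so the only pole crossed is $z=1$. It contributes
$$\frac{(1-A)(1-B)}{1-AB}\Big(\mathcal A(A,B;1)-\frac{(q-1)(AB)^m}{qAB-1}\mathcal A(B^{-1},A^{-1};1)\Big)=:\sum_{i,j\ge1}\Pi_{i,j}(m)\frac{s^is'^j}{i!\,j!}.\tag{2.2}$$
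On the new contour, $\Phi-1=O_q(|ss'|q^{m/4})$. By Cauchy's estimates, the remaining integral contributes $O(m^{i+j-2}H^{-1/4})$ to (2.1).

The terms of (2.2) of highest degree in $m$ come from $ss'(e^{m(s+s')}-1)/(s+s')$, which gives the stated leading term. Since $\mathcal A(A,B;1)=1+O(ss')$, expansion to first order gives $\Pi_{1,1}=m-q/(q-1)$.

For $\mu$, use Parseval and Proposition 4 with $a=a'=0$. The diagonal term is the density $1-1/q$ of squarefree polynomials. ∎

**Proof of Corollary 3.** We have $\partial_AR_n(1,\chi)=-\operatorname{Tr}\Theta_\chi^n$. Since $\mathcal A(1,1;z)=1+O((1-z)^2)$,
$$\partial_A\partial_B\mathcal R_m\big|_{A=B=1}=\frac{z-z^{N+1}}{(1-z)^2}+\phi_1(z)+z^N\phi_2(z),$$
where $\phi_1,\phi_2$ are independent of $N$ and holomorphic for $|z|<\sqrt q$. Apply Theorem 2 and Cauchy's estimates. ∎

## 3. Lower bounds for weights

Schemes are separated and of finite type over $\mathbb F_p$. Sheaves are constructible $\overline{\mathbb Q}_\ell$-sheaves, and cohomology is geometric. We use weights and perverse sheaves as in [De, BBD]. On a smooth variety, put $\mathbb DK=R\mathcal Hom(K,\overline{\mathbb Q}_\ell)$. We write $L_\psi(F)$ for the Artin–Schreier sheaf of a function $F$.

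Deligne's condition "weights $\ge w$" is not preserved by restriction to subvarieties, so we need a substitute.

Call a sheaf *$w$-extendable* if it is a pullback of a lisse sheaf, pointwise pure of weight $\ge w$, on a proper $\mathbb F_p$-scheme. Let $\mathcal P_w(Z)$ be the category generated, under shifts, cones and direct summands, by the complexes $Rg_*L$ with $g:Z'\to Z$ proper and $L$ $w$-extendable.

**Lemma 5.**

1. *The classes $\mathcal P_w$ are stable under $g^*$, $Rg_!$ and $Rg_*$, and $\mathcal P_w\otimes\mathcal P_{w'}\subset\mathcal P_{w+w'}$.*
2. *If $K\in\mathcal P_w(Z)$, then every $H^i(Z,K)$ has weights $\ge w$.*
3. *If $g$ is surjective and $g^*K\in\mathcal P_w$, then $K\in\mathcal P_w$.*
4. *If $g$ is finite and $g_*K\in\mathcal P_w$, then $K\in\mathcal P_w$.*
5. *Let $L$ be a rank one lisse sheaf of $p$-power order on $\mathbb A^1\times Z$, with constant positive Swan conductor at infinity. Then the dual of the lisse sheaf $R^1\pi_!L$ lies in $\mathcal P_{-1}(Z)$.*

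*Proof.* Stability under $g^*$ and $\otimes$ follows from proper base change and Künneth. For $Rg_!$, note that if $L$ on $Z'$ comes from a proper scheme $\bar Z$, it extends to any compactification of $Z'$ over $Z\times\bar Z$.

For $Rg_*$ and for (2), it suffices to prove the following claim. For any $g:Z'\to Z$ and any $w$-extendable $L$, the complex $Rg_*L$ lies in the subcategory generated by the generators with *smooth* source. Over $\operatorname{Spec}\mathbb F_p$, these have weights $\ge w$ by [De].

We use induction on $\dim Z'$. By de Jong [dJ], there is an alteration $\pi:Z''\to Z'$ such that $Z''$ is the complement of a strict normal crossings divisor in a smooth scheme proper over $Z\times\bar Z$. The higher direct images of $\pi^*L$ under this open immersion are sums of twists $L(-i)$, $i\ge0$, on closed strata. So the claim holds for $Rg_*R\pi_*\pi^*L$. Over a dense open subset of $Z'$, the sheaf $L$ is a summand of $R\pi_*\pi^*L$. The complement and its preimage have smaller dimension, so the claim follows.

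(3) Over a dense open subset of the reduced target, some finite flat cover factors through $g$. Use its trace map and noetherian induction.

(4) After a surjective base change, the reduced source is a disjoint union of sections. Apply (3).

(5) Each geometric stalk is a summand of $H^1$ of a cyclic $p$-power cover of $\mathbb P^1$ branched at one point. Such a curve has $p$-rank zero by the Deuring–Shafarevich formula. By spreading out and (3), we may assume that the sheaf is a summand of $R^1$ of a smooth proper family of these curves, with level $4$ structure. The $p$-rank zero locus in the moduli space of principally polarized abelian varieties with level structure is proper [Oo]. Hence the dual of this $R^1$ is $(-1)$-extendable. ∎

### Nearby cycles

We will take nearby cycles $\Psi$ at $s=0$ of finitely many complexes on schemes over the $s$-line. Pass to a finite extension of the henselian trait at $s=0$ over which inertia acts unipotently on all of them. A choice of uniformizer and its $\ell$-power roots defines the Frobenius action. The weights do not depend on these choices. We use three standard facts.

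**(Ψ1)** The functor $\Psi$ commutes with proper direct images, smooth pullbacks, and external products over the trait [Il, §4].

**(Ψ2)** Let $i$ and $j$ be the inclusions of the special and generic fibres. Then $i^*Rj_*K$ is the fibre of the monodromy map $\Psi K\to\Psi K(-1)$. Also, $\Psi K$ is a summand of $i^*Rj_*(K\otimes\mathrm{Log})$, where $\mathrm{Log}$ is a sufficiently long unipotent local system with graded pieces $\overline{\mathbb Q}_\ell(-v)$, $v\ge0$. Indeed, the latter complex is the fibre of a high power of the nilpotent monodromy map [Be]. Over an arbitrary trait, both statements hold for the unipotent part of $\Psi$.

**(Ψ3)** On the affine $y$-line, $\Psi L_\psi(y/s^p)=0$. This follows from the Katz–Laumon local acyclicity theorem [La, 1.3.1.2].

By (Ψ2), $\Psi$ preserves $\mathcal P_w$. Conversely, if $\Psi K$ lies in $\mathcal P_w$ along a subscheme of the special fibre, so does $i^*Rj_*K$. By the trace map, this last conclusion also holds over the original trait.

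## 4. The local model

Fix $e\ge10$ prime to $p$. For $\rho\ge0$, let $S_\rho$ be the affine space of Laurent polynomials
$$F=\tau^e+\sum_{-\rho\le j<e}z_j\tau^j.$$
Let $V^\pm$ be the sheaves on $S_\rho$ with stalks $H^1_c(\mathbb G_m,L_\psi(\pm F))$. They have pointwise weights $\le1$. For $\nu=(a,b,a',b')$, put $|\nu|=a+b+a'+b'$ and
$$\mathcal G_\nu=\textstyle\bigwedge^aV^+\otimes\operatorname{Sym}^bV^+\otimes\bigwedge^{a'}V^-\otimes\operatorname{Sym}^{b'}V^-.\tag{4.1}$$

Let $V$ be the weight one quotient of $V^+$ on a dense open set, and let $N_\rho$ be its rank. If $\rho=0$, then $V=H^1_c(\mathbb A^1,L_\psi(F))$ is lisse on all of $S_0$, and $N_0=e-1$. If $\rho\ge1$, then $V=V^+$ and $e<N_\rho\le e+\rho$.

**Lemma 6.** *The geometric monodromy group $G$ of $V$ contains $SL(V)$, and $\det$ is nontrivial on $G$.*

*Proof.* Average $|\sum_{x\in\mathbb F_Q^\times}\psi(F(x))|^4$ over $S_\rho(\mathbb F_Q)$. Since $p$ is odd, the sums over $z_1$ and $z_2$ leave only diagonal terms, and the average is asymptotic to $2Q^2$. So the fourth moment of $G$ is $2$. The group $G$ is semisimple [De]. By Larsen's alternative [K2, Theorem 1.1.6], it either contains $SL(V)$ or is finite and irreducible.

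In the second case every Frobenius element has a scalar power, so its eigenvalues have equal $p$-adic valuation. Its determinant lies in $\mathbb Z[\zeta]$, where $\zeta=\zeta_p$, and has absolute value $Q^{N_\rho/2}$. This ring has a single prime above $p$. Hence every trace has valuation at least that of $\sqrt Q$. We contradict this in each case.

- If $\rho\ge1$, the trace is congruent to $1$ modulo $\zeta-1$.
- If $\rho=0$ and $p=3$, then $F$ can take arbitrary values on $\mathbb F_9$. The exponential sum can thus equal $8+\zeta$, which is not divisible by $3$.
- If $\rho=0$ and $p\ge5$, put $i=\lceil(p-1)/4\rceil<(p-1)/2$ and take $F=\tau^e+\sum_{j=0}^4z_j\tau^j$. The polynomial $\sum_{x\in\mathbb F_p}\binom{F(x)}i$ in $z_0,\dots,z_4$ has degree at most $i<p$. It is nonzero modulo $p$, since any monomial $\prod z_j^{v_j}$ with $\sum v_j=i$ and $\sum jv_j=p-1$ has a nonzero coefficient. So it is nonzero at some $\mathbb F_p$-point. Expanding in powers of $\zeta-1$ shows that $\sum_x\zeta^{F(x)}$ then has $(\zeta-1)$-adic valuation at most $i$.

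Thus $G\supset SL(V)$.

Up to sign, the determinant of Frobenius is $\sum_f\psi(\sum_{f(x)=0}F(x))$. Here $f$ is monic of degree $N_\rho$, with $f(0)\ne0$ if $\rho\ge1$. Averaging over $F$ leaves only those $f$ whose roots have vanishing $j$th power sums for $-\rho\le j<e$. Expanding $f'/f$ at $\infty$ and at $0$ gives $\deg f'\le N_\rho-e-1<\rho$ and $\tau^\rho\mid f'$. So $f'=0$, and the average is $O(Q^{N_\rho/p})=o(Q^{N_\rho/2})$. The determinant is therefore not geometrically constant. ∎

Fix $r\ge0$. Let $S=S_{r+1}$, let $j$ be the inclusion of $S\setminus S_r$, and put $\mathcal T_\nu=\mathcal G_\nu\otimes Rj_*\overline{\mathbb Q}_\ell$. Define
$$w(\nu,e)=\begin{cases}-|\nu|+1&\text{if }\min(a,a')\le e-2,\\-|\nu|&\text{otherwise.}\end{cases}$$

**Lemma 7.** *All weights of $H^*(S,\mathbb D\mathcal T_\nu)$ are at least $w(\nu,e)$.*

*Proof.* The groups $H_c^*(S,\mathcal T_\nu)$ lie in a long exact sequence with $H_c^*(S,\mathcal G_\nu)$ and $H_c^*(S_r,\mathcal G_\nu)(-1)$. Their weights are thus at most $|\nu|+2\dim S$. Call the part of exactly this weight the *top part*. By duality, it remains to show that the top part vanishes when $\min(a,a')\le e-2$.

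For each of $S$ and $S_r$, the top part of the corresponding term is, up to twist, the space of $G$-coinvariants of (4.1) formed from $V$ and $V^\vee(-1)$. By Pieri's rule, $\bigwedge^a\otimes\operatorname{Sym}^b$ is a sum of hook Schur functors with at most $a+1$ rows. Two hook representations that agree on $SL(V)$ differ by $\det^c$ with $|c|\le1$. By Lemma 6, the $G$-coinvariants therefore equal the $GL(V)$-coinvariants. These vanish unless $a+b=a'+b'=:n_0$, which we now assume.

Cup product gives a pairing $V^+\otimes V^-\to\overline{\mathbb Q}_\ell(-1)$ on all of $S$. The $n_0!$ complete contractions give a map
$$(V^+)^{\otimes n_0}\otimes(V^-)^{\otimes n_0}\to\overline{\mathbb Q}_\ell[\mathfrak S_{n_0}](-n_0).$$
Applying the idempotents that define (4.1) gives a map $\mathcal G_\nu\to I$, with $I$ geometrically constant.

By Schur–Weyl duality, contraction identifies the $GL(V)$-coinvariants with the blocks of the group algebra indexed by partitions with at most $\dim V$ rows. The blocks that meet $I$ have at most $\min(a,a')+1\le e-1$ rows. So $\mathcal G_\nu\to I$ induces an isomorphism of top parts, both on $S$ and on $S_r$.

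The top part for $\mathcal T_\nu$ therefore equals that for $I\otimes Rj_*\overline{\mathbb Q}_\ell$. This is zero, because $R\Gamma_c(\mathbb A^1,Rj_*\overline{\mathbb Q}_\ell)=0$ for $j:\mathbb G_m\to\mathbb A^1$. ∎

Now define $\widetilde{\mathcal T}_\nu$ on $S\times\mathbb G_m$ in the same way, with $F/s^p$ in place of $F$. Let $S^\circ\subset S$ be the subspace where $z_j=0$ unless $j$ is a positive multiple of $p$.

**Lemma 8.** *The restriction of $\Psi\mathbb D\widetilde{\mathcal T}_\nu$ to $S^\circ$ lies in $\mathcal P_{w(\nu,e)}$.*

*Proof.* Let $j=p^vj_0>0$, with $v\ge1$ and $p\nmid j_0$. After a radicial base change, Artin–Schreier equivalence replaces $z_j\tau^j$ in $F$ by
$$s^{p-p^{1-v}}z_j^{1/p^v}\tau^{j_0}.$$
So after a change of coordinates that is the identity at $s=0$, the complex does not depend on these $z_j$. Its nearby cycles along $S^\circ$ are thus pulled back from the origin, and it suffices to bound the weights of that stalk.

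The complex is equivariant for the contracting action
$$(z_j,s)\mapsto(\lambda^{p(e-j)}z_j,\lambda^es).$$
Hence the inertia representation on the stalk is invariant under all dilations of $s$. So is each irreducible constituent, since $\overline{\mathbb F}_p^\times$ is divisible. Such a constituent descends through $s\mapsto s^d$ for every $d$ prime to $p$. Its Swan conductor is then divisible by all such $d$, so it is tame.

Substitute $s=\sigma^d$, with $d$ a suitable multiple of $e$ prime to $p$, so that inertia acts unipotently on the stalk. The action now trivializes the family over $\sigma\ne0$, with fibre $(S,\mathcal T_\nu)$.

For a complex on affine space equivariant under a contracting $\mathbb G_m$-action, the stalk at the origin equals the global cohomology [Sp]. The same then holds for extensions of such complexes. By (Ψ2), our stalk is a summand of
$$R\Gamma(S,\mathbb D\mathcal T_\nu)\otimes R\Gamma(\mathbb G_m,\mathrm{Log}).$$
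The second factor has weights $\ge0$, so Lemma 7 completes the proof. ∎

## 5. The global weight bound

Fix $m$, $n$ and $\nu=(a,b,a',b')$ as in Proposition 4, and fix $r\ge0$. Choose $e_0\in\{10,11,12\}$ with $p\nmid e_0(e_0+1)$. Put
$$k=\Big\lfloor\frac m{e_0+2}\Big\rfloor,\qquad m_1=(e_0+2)k-1<m,\qquad\gamma=k-\frac m{2e_0-2}\ge\frac m{39}-1.$$
In this section assume $\gamma>0$.

Choose $l$ with $p^l>m$. Let $\mathcal W$ be the affine space of Witt vectors $\mathbf w=(w_0,\dots,w_{l-1})$ of polynomials in $t$ without constant term, subject to $p^{l-1-i}\deg w_i\le m$. It is a group. Each $\mathbf w$ defines a rank one sheaf $L_{\mathbf w}$ on $\mathbb A^1$, with $L_{(0,\dots,0,F)}=L_\psi(F)$.

By Artin–Schreier–Witt theory [Br, K1], this gives a surjective homomorphism from $\mathcal W(\mathbb F_Q)$ to the characters of level $m$. The primitive characters correspond to the dense open set $\mathcal W^\circ$ on which the Swan conductor is $m$.

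Let $\mathcal B$ be the product of $\mathcal W^\circ$ with the space of distinct points $\alpha_1,\dots,\alpha_k\in\mathbb A^1$. Let $\mathcal X=\mathcal B\times\mathbb A^M$ parametrize in addition the functions
$$F=P(t)+\sum_{i=1}^k\sum_{j=1}^{r+1}\frac{c_{i,j}}{(t-\alpha_i)^j},\qquad\deg P\le m_1.$$
Thus $M=m_1+1+k(r+1)$. Put $\delta=\dim\mathcal X$ and $L=L_{\mathbf w}\otimes L_\psi(F)$.

Define $\mathcal G$ on $\mathcal X$ by (4.1), using
$$V^\pm=H^1_c(\mathbb A^1\setminus\{\alpha_i\},L^{\pm1}).$$
The other cohomology groups vanish, because $L$ has Swan conductor $m$ at infinity. Let $j$ be the inclusion of the open set $\prod_ic_{i,r+1}\ne0$, and put $\mathcal T=\mathcal G\otimes Rj_*\overline{\mathbb Q}_\ell$.

**Proposition 9.** *All weights of $H_c^*(\mathcal X,\mathcal T)$ are at most $2\delta+2n-\gamma$.*

*Proof.* Put $K=\mathbb D\mathcal T$. By duality, we must show that $H^*(\mathcal X,K)$ has weights $\ge-2n+\gamma$.

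**Step 1: weak Lefschetz.** The sheaf $\mathcal H^i\mathcal T$ vanishes unless $0\le i\le k$. It is supported in codimension $\ge i$ and has pointwise weights $\le2n+2i$. Therefore $K\in{}^pD^{\ge\delta}$, and $K$ has weights $\ge-2n-k$ in Deligne's sense. For $i\ge2k$, the weights of $H^i(\mathcal X,K)$ are thus at least $-2n+k$, which suffices.

Let $J:\mathcal X\to\mathcal B\times\mathbb P^M$ be the standard compactification, and put $D=\prod(t-\alpha_i)$. Inside the hyperplane at infinity, with coordinates $[P:c]$, define
$$Y=\{c=0,\ D^{e_0}\mid P\}.$$
This is a $\mathbb P^{2k-1}$-bundle over $\mathcal B$. Its complement in $\mathcal B\times\mathbb P^M$ is covered by $M+1-2k$ open sets affine over $\mathcal B$.

We have $RJ_*K\in{}^pD^{\ge\delta}$. By Artin vanishing [BBD, §4.1] and Mayer–Vietoris, its direct image with compact supports from this complement to $\mathcal B$ lies in perverse degrees at least
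$$\delta-(M-2k)=\dim\mathcal B+2k.$$
It therefore lies in ordinary degrees $\ge2k$. Hence
$$H^i(\mathcal X,K)\hookrightarrow H^i(Y,RJ_*K)\qquad(i<2k).$$
By Lemma 5(2), it suffices to prove that $RJ_*K|_Y\in\mathcal P_{-2n+\gamma}$.

Let $\Omega$ be the space of tuples $(\mathbf w,\alpha,P,c,s)$ with $(P,c,s)\ne0$. Map it to $\mathcal B\times\mathbb P^M$ by $[P:c:s^p]$. This map is a universal homeomorphism followed by a smooth surjection. The pullback $\widetilde{\mathcal T}$ of $\mathcal T$ is defined using $L=L_{\mathbf w}\otimes L_\psi(F/s^p)$. Let $\widetilde Y$ be the preimage of $Y$. By §3, it suffices to prove
$$\Psi\mathbb D\widetilde{\mathcal T}\big|_{\widetilde Y}\in\mathcal P_{-2n+\gamma}.\tag{5.1}$$

Note that $P'\ne0$ everywhere on $\widetilde Y$. Indeed, by the choice of $e_0$, a $p$th power divisible by $D^{e_0}$ is divisible by $D^{e_0+2}$, whose degree exceeds $m_1$.

**Step 2: normal forms.** Let $(\mathcal O,\mathfrak m)$ be the henselian local ring of a smooth variety at a closed point. Let $\mathcal O\{u\}$ be the henselization of $\mathcal O[u]$ at $(\mathfrak m,u)$. Suppose that $\Phi\in u^{-d}\mathcal O\{u\}$ has reduction of order $e$ modulo $\mathfrak m$, where $e\in\mathbb Z$ is prime to $p$. We claim that, after a finite extension of the residue field,
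$$\Phi=\tau^e+\sum_{-d\le j<e}z_j\tau^j,\qquad\tau\in u\,\mathcal O\{u\}^\times,\quad z_j\in\mathfrak m.\tag{5.2}$$

Modulo $\mathfrak m$, extract an $e$th root. Replacing $\tau$ by $\tau(1+v)$, with $v\in\mathfrak m^i[[u]]$, changes the right side by $ev\tau^e$ modulo $\mathfrak m^{i+1}$. Successive approximation thus gives a formal solution. Nested Artin approximation [Po] replaces it by a henselian solution in which the $z_j$ remain independent of $u$. This proves the claim.

Differentiating (5.2) along a tangent vector $\partial$ at the closed point gives
$$\partial\Phi\equiv\sum_j(\partial z_j)\tau^j\pmod{u^e}.\tag{5.3}$$

Now fix a closed point $y\in\widetilde Y$, with polynomial $P_0$, and enlarge its residue field as needed. Let $\Sigma$ consist of $\infty$ and the zeros of $P_0'$. It contains the points $\alpha_i(y)$, which we call *marked*. At $\xi\in\Sigma$ use the parameter $u=t-\alpha_i$ if $\xi$ is marked, $u=1/t$ if $\xi=\infty$, and $u=t-\xi$ otherwise.

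Put $e_\xi=1+\operatorname{ord}_u(dP_0/du)$, which is prime to $p$. The terms of $P_0$ of order less than $e_\xi$ form a $p$th power $h_\xi(u)^p$. The function
$$F_\xi=F-h_\xi^p+s^{p-1}h_\xi$$
satisfies $L_\psi(F_\xi/s^p)\cong L_\psi(F/s^p)$. Put $F_\xi$ in the form (5.2), over the local ring in the variables $(\alpha,P,c,s)$. There are three cases.

- *Marked $\xi=\alpha_i(y)$.* We obtain the model of §4, with $e_\xi\ge e_0$. The coefficient $z_{-r-1}$ is a unit times $c_{i,r+1}$.
- *Other finite $\xi$.* We obtain a polynomial of degree $e_\xi$. Translate $\tau$ to remove $z_{e_\xi-1}$.
- *$\xi=\infty$.* We obtain a polynomial in $1/\tau$ of degree at most $m_1$, without constant term.

Let $S_\xi$ be the affine space of the remaining coefficients $z_j$.

Near a finite $\xi$, the sheaf $L_{\mathbf w}$ is étale locally trivial. Near $\infty$, the Witt vectors whose $i$th component has pole order at most $m/p^{l-1-i}$ form a group that does not depend on the parameter. Splitting off polar parts one component at a time shows that, for any parameter, this group is the direct sum of $\mathcal W$ and the regular Witt vectors. So $L_{\mathbf w}$ is étale locally isomorphic to $L_{\mathbf w'}$ in the coordinate $1/\tau$, where $\mathbf w\mapsto\mathbf w'$ is an automorphism of $\mathcal W$ over $\mathcal O$. It preserves Swan conductors, and hence $\mathcal W^\circ$.

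On an étale neighbourhood of $y$ we obtain a map
$$(s,\mathbf w',z):\ \Omega\longrightarrow\mathbb A^1\times\mathcal W^\circ\times\prod_{\xi\in\Sigma}S_\xi.\tag{5.4}$$
This map is smooth at $y$. It suffices to check that the differentials of the $z_j$ are independent with $s$ fixed. By (5.3), we can prescribe them in the following order.

1. Varying $c$ gives arbitrary polar parts at the marked points.
2. Varying the coefficients of $P$ in degrees greater than $1+\deg P_0'$ gives all coordinates at $\infty$.
3. Varying $P$ in degrees less than $\deg P_0'$ gives arbitrary classes modulo $u^{e_\xi-1}$ at all finite $\xi$, by the Chinese remainder theorem.
4. Varying $\alpha_i$ adds a multiple of $P_0'$ to the germ at that marked point, which gives its coefficient $z_{e_\xi-1}$. Since $c=0$ at $y$, the other germs are unaffected.

**Step 3: factorization.** Let $\pi:\Omega\times(\mathbb P^1)^{2n}\to\Omega$ be the projection. Over $s\ne0$, put
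$$\mathcal F=\bigotimes_{v\le n}L(x_v)\otimes\bigotimes_{v>n}L^{-1}(x_v)\otimes Rj_*\overline{\mathbb Q}_\ell,$$
where $L^{\pm1}$ is extended by zero at the $\alpha_i$ and at $\infty$. On a space with $d$ such factors $\mathbb P^1$, we include the Tate twist $(d)$ in $\mathbb D$. Then $\mathbb D$ commutes with $R\pi_*$ up to shift. We suppress shifts, which do not affect membership in $\mathcal P_w$.

Let $\theta$ be the character $1\otimes\mathrm{sgn}\otimes1\otimes\mathrm{sgn}$ of $\Gamma=\mathfrak S_a\times\mathfrak S_b\times\mathfrak S_{a'}\times\mathfrak S_{b'}$. By Künneth and (Ψ1), the complex $\Psi\mathbb D\widetilde{\mathcal T}$ is the $\theta$-isotypic part of $R\pi_*\Psi\mathbb D\mathcal F$.

Suppose that some $x_v$ is neither a puncture nor a zero of $F'$. Then $F(x_v)$ can replace $x_v$ as an étale coordinate, and $\Psi\mathbb D\mathcal F$ vanishes there by (Ψ1) and (Ψ3). The same support statement holds in each model.

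Stratify $\widetilde Y$ by the degree of $P'$ and its number of distinct zeros. Take a small étale neighbourhood of $y$ in its stratum. On it, each Hensel factor of $P'$ has a single geometric root. After a finite surjective base change, these roots and $\infty$ become disjoint sections indexed by $\Sigma$. Call the resulting reduced scheme $Z$. By Lemma 5(3), it suffices to prove (5.1) on each such $Z$.

Over $Z$, the complex $\Psi\mathbb D\mathcal F$ is supported on disjoint sections indexed by maps $\varphi:\{1,\dots,2n\}\to\Sigma$. Near such a section, (5.4) and the coordinates $\tau$ give a smooth map to a product of model spaces over the $s$-line. Here $\mathcal W^\circ$ belongs to the factor at $\infty$.

Under this map, $\mathcal F$ is the pullback of the external product of the model complexes $\mathcal F_\xi$, where $\mathcal F_\xi$ involves the variables in $\varphi^{-1}(\xi)$. The identification is equivariant for the stabilizer of $\varphi$ in $\Gamma$, since the same trivialization is used for every variable near $\xi$.

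The $\Gamma$-orbits of the maps $\varphi$ correspond to decompositions $\nu=\sum_\xi\nu_\xi$. Thus (Ψ1) gives
$$\Psi\mathbb D\widetilde{\mathcal T}\big|_Z\cong\bigoplus_{\nu=\sum\nu_\xi}\ \bigotimes_{\xi\in\Sigma}K_\xi(\nu_\xi),\tag{5.5}$$
where $K_\xi(\nu_\xi)$ is the $\theta$-part of the pullback of $\Psi\mathbb D\mathcal F_\xi$ along the section.

**Step 4: weights of the factors.** Suppose that $\xi$ is unmarked, possibly $\infty$. The direct image of $\mathbb D\mathcal F_\xi$ is a tensor product of $|\nu_\xi|$ sheaves covered by Lemma 5(5). At $\infty$, this uses $m_1<m$. Its nearby cycles therefore lie in $\mathcal P_{-|\nu_\xi|}$. The model polynomial never has zero derivative, so the support of $\Psi\mathbb D\mathcal F_\xi$ is finite over the model base. Lemma 5(4) now gives
$$K_\xi(\nu_\xi)\in\mathcal P_{-|\nu_\xi|}.$$

Suppose that $\xi$ is marked. On $Z$, the function $F_\xi=P-h_\xi^p$ is regular, vanishes at $u=0$, and has derivative of order $e_\xi-1$ there. Hence $Z$ maps into $S^\circ$, and the section is $\tau=0$. Over $S^\circ$, the model nearby cycles are supported where every variable is $0$ or $\infty$. So $K_\xi(\nu_\xi)$ is a summand of the pullback of the complex in Lemma 8, and
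$$K_\xi(\nu_\xi)\in\mathcal P_{w(\nu_\xi,e_\xi)}.$$

A marked point thus gains one unit of weight unless $\min(a_\xi,a'_\xi)\ge e_0-1$. In each summand of (5.5), the number of such exceptions is at most
$$\frac{\min(a,a')}{e_0-1}\le\frac m{2e_0-2}.$$
At least $\gamma$ marked points therefore gain. Since $\sum|\nu_\xi|=2n$, this proves (5.1). ∎

## 6. Proof of Proposition 4

Work over $\mathbb F_Q$, where $Q$ is any power of $p$. For $f,g\in\mathcal M_n$, orthogonality gives
$$\kappa(f,g):=\mathbb E_m\chi(f)\overline{\chi(g)}=\frac{Q\,\mathbf 1_{\deg(f-g)<n-m}-\mathbf 1_{\deg(f-g)\le n-m}}{Q-1}.$$
Put
$$\Delta(Q)=\sum_{f\ne g}\mu_b(f)\mu_{b'}(g)\kappa(f,g).$$
It suffices to prove $|\Delta(q)|\le C^nq^{n-\gamma/2}$. We may assume $n\ge m$, since otherwise $\Delta=0$.

### The bound as $Q\to\infty$

We first prove
$$\Delta(Q)=O_{p,n,m}(Q^{n-\gamma/2}).\tag{6.1}$$
If $\gamma\le0$, this follows from the Riemann hypothesis. Assume $\gamma>0$.

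Let $D$ be a prime of degree $k$. Removing its Euler factor changes each $\lambda_a$ and $\eta_b$ by $O(Q^{-k/2})$. It changes the unnormalized diagonal sum by $O(Q^{n-k})$. So restricting $\Delta$ to pairs with $(fg,D)=1$ costs $O(Q^{n-k/2})$.

Put $\omega=f'/f-g'/g$. If $\omega=0$ and $f\ne g$, then $f=f_0f_1^p$ and $g=f_0g_1^p$, with $f_1\ne g_1$ monic of some degree $d$. The condition $\kappa(f,g)\ne0$ forces $pd\ge m$. These pairs contribute
$$O\Big(\sum_{d\ge m/p}Q^{n-(p-2)d}\Big)=O(Q^{n-m/3}).$$
Consequently, for every $D$,
$$\Delta(Q)=\sum_{r=0}^{2n}T_r(D)+O(Q^{n-k/2}),\qquad T_r(D)=\sum_{\substack{(fg,D)=1\\\operatorname{ord}_D\omega=r}}\mu_b(f)\mu_{b'}(g)\kappa(f,g).\tag{6.2}$$

The group $\mathfrak S_k$ acts on $(\mathcal X,\mathcal T)$. Twist this pair over $\mathbb F_Q$ by a $k$-cycle, which changes neither weights nor Betti numbers. At a rational point of the twist, the $\alpha_i$ are the conjugate roots of a prime $D$ of degree $k$, and the $c_{i,j}$ are the conjugates of $c_{1,j}\in\mathbb F_{Q^k}$. The trace of Frobenius on $\mathcal T$ there is
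$$(-1)^{a+a'}\big(1-Q^k\mathbf 1_{c_{1,r+1}=0}\big)\sum_{(fg,D)=1}\mu_b(f)\mu_{b'}(g)\chi_L(f)\overline{\chi_L(g)},$$
where $\chi_L$ is the character attached to $L$.

Averaging over $\mathbf w$ and $P$ produces $\kappa(f,g)$, because $\deg P<m$. Next, we have
$$\frac{f'}f=-\sum_{j\ge1}(t-\alpha)^{j-1}\sum_{f(x)=0}(x-\alpha)^{-j}.$$
So the weighted average over $c$ produces
$$\mathbf 1_{\operatorname{ord}_D\omega\ge r+1}-\mathbf 1_{\operatorname{ord}_D\omega\ge r}=-\mathbf 1_{\operatorname{ord}_D\omega=r}.$$
Up to sign, the average of $T_r(D)$ over $D$ is therefore the average trace of $\mathcal T$ over the $(1+o(1))Q^\delta$ rational points of the twist. By the trace formula and Proposition 9, it is $O(Q^{n-\gamma/2})$. Averaging (6.2) over $D$ proves (6.1).

### The bound for fixed $q$

Let $\Sigma_v(Q)$ be the sum of $\mu_b(f)\mu_{b'}(g)$ over pairs with $\deg(f-g)<n-v$. Then
$$(Q-1)\Delta(Q)=Q\Sigma_m-\Sigma_{m-1}-(Q-1)\Sigma_n.\tag{6.3}$$
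We express each $\Sigma_v$ as an exponential sum of bounded degree. A low-degree parametrization of squarefree polynomials is used for the same purpose in [GWX], following Sawin and Shusterman.

A monic $d$ of degree $b\ge1$ is squarefree exactly when $u_1d+u_2d'=1$ has a solution with $\deg u_1<b-1$ and $\deg u_2<b$. The solution is then unique. For such $d$, the Hasse–Davenport relation gives
$$\sum_{y\bmod d}\psi(\operatorname{Tr}y^2)=\mathfrak g_Q^{\,b}\,\mu(d),\qquad\mathfrak g_Q=-\sum_{x\in\mathbb F_Q}\psi(x^2),\qquad\mathfrak g_{p^j}=\mathfrak g_p^{\,j}.$$
Here $\operatorname{Tr}y^2$ is the coefficient of $t^{b-1}$ in the remainder $u_4$ defined by $d'y^2=u_3d+u_4$.

Introduce these variables for the divisors of both $f$ and $g$, together with the complementary divisors. Then $\mathfrak g_Q^{\,b+b'}\Sigma_v(Q)$ is an exponential sum with linear phase over an affine $\mathbb F_p$-scheme. This scheme is defined by $O(n)$ equations of degree at most $3$ in $O(n)$ variables.

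For bounded degrees, Katz [K3, Theorem 12] bounds the total compactly supported Betti number of such a sum exponentially in the number of variables and equations, uniformly in $p$. Hence (6.3) gives
$$(p^j-1)\Delta(p^j)=\sum_i n_i\beta_i^{\,j}\qquad(j\ge1),$$
with distinct $\beta_i$ and nonzero integers $n_i$ satisfying $\sum|n_i|\le C^n$.

By (6.1), the generating series of this sequence converges in the disc of radius $p^{-(n+1-\gamma/2)}$. It has a pole at each $\beta_i^{-1}$, so $|\beta_i|\le p^{n+1-\gamma/2}$ for every $i$. Taking $p^j=q$ gives $|\Delta(q)|\le C^nq^{n-\gamma/2}$. Since $\gamma/2\ge m/78-1/2$, Proposition 4 follows. ∎
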